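\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}

\title{A Driven Tagged Particle in Symmetric Exclusion Processes\\ with and without Removals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a driven tagged particle in a finite-range symmetric exclusion process on $\Z^d$. If the particle is pushed by a constant field of any strength, or has nearest-neighbor rates with a nonzero drift, we prove a strong law of large numbers with a nonzero velocity and a functional central limit theorem. This holds in every dimension and at every density below one; only the one-dimensional nearest-neighbor exclusion process has to be excluded. It proves, for these rates, a conjecture of Landim, Olla and Volchan. For Wang's model, in which particles are removed behind the tagged particle, we prove the central limit theorem without the large-speed condition, compute the variance, and treat general finite-range rates. We also show that, without removals and for $d\ge6$, some finite-range rates with a nonzero drift give zero velocity.
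\end{abstract}

\section{Introduction}
Consider particles on $\Z^d$ which jump with symmetric rates $p(\cdot)$, and one tagged particle which jumps with different rates $q(\cdot)$. A jump onto an occupied site is cancelled. The untagged particles start from a Bernoulli product measure of density $\rho$. We ask whether the position $X_t$ of the tagged particle has a nonzero velocity and Gaussian fluctuations.

When $q=p$, the Bernoulli measures are reversible for the environment seen from the tagged particle. The law of large numbers \cite{Sa} and the invariance principle \cite{KV} rest on this fact; the one-dimensional nearest-neighbor case is subdiffusive \cite{Ar}. For a driven particle, no useful invariant measure is known explicitly. Landim, Olla and Volchan \cite{LOV} proved that $X_t$ is of order $\sqrt t$ in the one-dimensional nearest-neighbor case. Their conjecture, in the form recorded in \cite{W1,W2}, is that in all other cases $X_t$ grows linearly when $\sum_z zq(z)\ne0$. Loulakis \cite{Lo} obtained linear growth for weak driving, together with the Einstein relation, when $d\ge3$. Komorowski and Olla \cite{KO} treated environments with a spectral gap. The conjecture is listed as open for $d\le2$ in \cite{W1}, and we know of no central limit theorem in the setting of the conjecture. For a related one-dimensional model with overtaking, mean-field calculations and simulations even indicate a phase of zero velocity \cite{MMP}.

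The work closest to ours is that of Wang \cite{W1}. There $d=1$, $p$ has range two, the tagged particle jumps only by $+1$, and particles are removed when they get to its left. With $p_j=p(j)$ and $q_j=q(j)$, Wang proved a law of large numbers with speed $v=(1/q_1+\rho/p_2)^{-1}$ and a large deviation principle. A central limit theorem was proved when $v>p_1+3p_2$, which forces $\rho<1/3$. The remaining parameters were left open.

In this article we dispense with both the condition on the speed and the removal rule. Without removals, we prove the law of large numbers with a nonzero velocity and the functional central limit theorem in all dimensions (Theorem \ref{thm:main}). The hypothesis on $q$ covers every constant field and all nearest-neighbor rates with a nonzero drift. With removals, a positive drift is enough, and we find the variance for Wang's rates (Theorem \ref{thm:rem}). Lastly, the conjecture is false if it is read as a statement about all finite-range $q$ (Theorem \ref{thm:zero}). So Theorem \ref{thm:main} does need a hypothesis beyond a nonzero drift.

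Several tools come from earlier work. Cups whose contents are revealed only when needed are taken from \cite{W1}. Bounding an exponential moment by a quadratic form is standard \cite[Appendix 1]{KL}, and comparison with the Bernoulli measure is also the basis of \cite{Lo}. Our regeneration times follow the scheme of Sznitman and Zerner \cite{SZ}, which was adapted to random walks on the exclusion process in \cite{ASV,HS}; see also \cite{HKT}. In those models the walk does not act on its environment. Here it does, and the main task is to show that the tagged particle cannot build a jam around itself. A velocity opposite to the drift was found for an asymmetric exclusion process in \cite{W2}, and a related effect is studied in the physics literature \cite{CMP}.

\section{Notations and Main Results}
The rates $p,q:\Z^d\to[0,\infty)$ are supported in $\{0<|z|\le r\}$, and $p(z)=p(-z)$. Put $\beta=\sum_zq(z)$ and $\bar q=\sum_zzq(z)$. An \emph{edge} is a pair $\{x,y\}$ with $p(y-x)>0$. Let $\Z^d_*=\Z^d\setminus\{0\}$. The configuration seen from the tagged particle is $\xi_t\in\{0,1\}^{\Z^d_*}$. With $h_x(\xi)=1-\xi(x)$, its generator is
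\begin{equation}
\mathcal Lf(\xi)=\sum_{\{x,y\}\subset\Z^d_*}p(y-x)\big(f(\xi^{x,y})-f(\xi)\big)+\sum_zq(z)h_z(\xi)\big(f(\theta_z\xi)-f(\xi)\big).
\end{equation}
Here $\xi^{x,y}$ is $\xi$ with the values at $x,y$ exchanged, $\theta_z\xi(x)=\xi(x+z)$ for $x\neq-z$, and $\theta_z\xi(-z)=\xi(z)$. We call the first sum $\mathcal L^{ex}f$. Always $X_0=0$. We write $\PP^\xi$ for the law with $\xi_0=\xi$, and $\PP$ for the law when $\xi_0$ has the Bernoulli product distribution $\mu_\rho$.

We use the following assumptions.
\begin{enumerate}[label=A\arabic*]
\item (No single file) The edges contained in $\Z^d_*$ make $\Z^d_*$ a connected graph.
\item (Driving) There are $\alpha\in\R^d$ and a finite $\Lambda\subset\Z^d_*$ containing $\pm\supp q$ such that
\[
Q(a)=\sum_{\{x,y\}\subset\Lambda}p(y-x)(a_x-a_y)^2+\sum_zq(z)\big(a_z^2-e^{-\alpha\cdot z}a_za_{-z}\big)
\]
is positive definite on $\R^\Lambda$.
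\end{enumerate}
Assumption A1 says that $p$ is irreducible and is not the one-dimensional nearest-neighbor rate. Assumption A2 does not involve $\rho$, and it is easy to check.

\begin{lemma}\label{lm:examples}
Assume A1 and $\bar q\ne0$. Then A2 holds in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item (Constant field) $q(z)=e^{\alpha\cdot z}s(z)$ for some $\alpha$ and some symmetric $s$.
\item (Nearest neighbor) $q$ is supported on $\{\pm e_1,\dots,\pm e_d\}$.
\item (One-sided) There is $u$ with $u\cdot z>0$ for all $z\in\supp q$.
\item (Slow) $q=\epsilon q_0$, where $q_0$ is arbitrary and $0<\epsilon<\epsilon_0(p,q_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\Lambda$ connected, so that the first sum in $Q$ vanishes only on constants. In (a), the second sum equals $\frac12\sum_zs(z)(e^{\alpha\cdot z/2}a_z-e^{-\alpha\cdot z/2}a_{-z})^2$. This is nonnegative, and it is positive on nonzero constants since $\bar q\neq0$.

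In (b), take $\alpha_i=\frac12\ln(q(e_i)/q(-e_i))$ if both rates are positive, and let $\alpha_i\to\pm\infty$ if exactly one is. The second sum tends to $\sum_i(\sqrt{q(e_i)}\,a_{e_i}-\sqrt{q(-e_i)}\,a_{-e_i})^2$. In (c), it tends to $\sum_zq(z)a_z^2$ when $\alpha=\lambda u$ and $\lambda\to\infty$. In both cases the limit of $Q$ is positive definite, and this is an open property.

In (d), let $\alpha$ be a small positive multiple of the drift of $q_0$, so that $\sum_zq_0(z)(1-e^{-\alpha\cdot z})>0$. For $a=t\one+w$ with $w\perp\one$ we get $Q(a)\ge c|w|^2+\epsilon(ct^2-C|w|^2)$.
\end{proof}

Our first theorem concerns the process without removals.

\begin{theorem}\label{thm:main}
Assume A1, A2 and $0<\rho<1$. There are $v\in\R^d$ with $\alpha\cdot v>0$ and a covariance matrix $\Sigma$ such that, under $\PP$,
\begin{equation}\label{eq:limits}
\frac{X_t}t\to v\quad\text{a.s.},\qquad\Big(\frac{X_{nt}-vnt}{\sqrt n}\Big)_{t\ge0}\Longrightarrow(\Sigma^{1/2}B_t)_{t\ge0},
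\end{equation}
where $B$ is a standard Brownian motion. Moreover, $u\cdot\Sigma u>0$ unless $u$ is orthogonal to $\supp q$.
\end{theorem}

In the \emph{model with removals}, $d=1$, the positive sites start from $\mu_\rho$, and the negative sites start empty. An untagged particle is deleted as soon as it is to the left of the tagged particle. In place of A1 and A2 we only ask that blocking particles can be removed.
\begin{enumerate}[label=A\arabic*,start=3]
\item For each $z>0$ in $\supp q$ there is a path of edges $z=x_0>x_1>\dots>x_j$ in $\Z_*$ with $x_j<0$.
\end{enumerate}
This holds for the rates of \cite{W1}, even if $p_1=0$. It also holds for every $q$ under A1: use the longest step of $p$, and replace it by a shorter one if it would land on $0$.

\begin{theorem}\label{thm:rem}
In the model with removals, assume A3, $\bar q>0$ and $0\le\rho\le1$. Then \eqref{eq:limits} holds with $v>0$ and $\Sigma=\sigma^2>0$. If $p$ has range two, $p_2>0$, and $q$ is nearest-neighbor with $q_1>q_{-1}\ge0$, then
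\begin{equation}\label{eq:explicit}
v=\frac{1-q_{-1}/q_1}{\ell},\qquad\sigma^2=\frac1{\ell^2}\Big(\frac{v+2q_{-1}}{q_1^2}+\frac{\rho(2-\rho)v}{p_2^2}\Big),\qquad\ell=\frac1{q_1}+\frac\rho{p_2}.
\end{equation}
\end{theorem}
In particular, Theorem 2.2 of \cite{W1} holds for all parameters, with $\sigma^2=v^3\big(q_1^{-2}+\rho(2-\rho)p_2^{-2}\big)$.

The last theorem shows that A2 cannot be replaced by $\bar q\ne0$ in Theorem \ref{thm:main}.

\begin{theorem}\label{thm:zero}
Let $d\ge6$. Consider the model without removals whose nonzero rates are
\[
p(\pm e_i)=1\quad(1\le i\le d),\qquad q(e_1)=k,\qquad q(-je_1)=1/k\quad(1\le j\le k),
\]
so that $\bar q=\frac{k-1}2e_1$. If $k$ is large enough, there is $\rho\in(0,\frac12)$ for which $X_t/t\to0$ in $L^2(\PP)$.
\end{theorem}

\begin{remark}
By \cite{LOV}, A1 cannot be dropped from Theorem \ref{thm:main}. We do not claim that A2 is necessary. We also do not decide whether a nonzero drift is compatible with zero velocity under A1 when $d\le5$.
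\end{remark}

The paper is organized as follows. Section \ref{sec:graph} contains the graphical construction. In Section \ref{sec:ball} we show that $\alpha\cdot X_t$ dominates the time during which a vacant site is near the tagged particle, and that this time is linear in $t$. For the second point, the vacant sites solve a heat equation with a dipole source at $X_t$, whose effect is summable over dyadic time scales. Section \ref{sec:regen} builds an approximate renewal structure and proves Theorem \ref{thm:main}. Theorems \ref{thm:rem} and \ref{thm:zero} are proved in Sections \ref{sec:rem} and \ref{sec:zero}.

\section{Graphical Construction and Regular Times}\label{sec:graph}
Place a cup at each $x\in\Z^d_*$, full if $\xi_0(x)=1$ and empty otherwise. Take independent Poisson clocks: one of rate $p(y-x)$ for each edge $\{x,y\}$ of $\Z^d$, and a \emph{jump clock} of rate $q(z)$ for each $z$. When an edge not containing $X$ rings, its two cups are exchanged, with their contents. When an edge containing $X$ rings, nothing moves. When the jump clock $z$ rings, the cup at $X+z$ is \emph{inspected}; if it is empty, it changes places with the tagged particle. A cup is \emph{touched} when it is inspected, or when an edge joining it to $X$ rings.

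The \emph{free path} $\phi_t(x)$ starts at $x$ and crosses every edge that rings at its current site, ignoring the tagged particle. Let $\Pi(s,t)$ count the rings of the jump clocks in $(s,t]$. Let $\G_t$ be generated by the clocks and by $X$ up to time $t$. It determines all motions and touches of cups up to time $t$. Put $\F_t=\G_t\vee\sigma(\xi_0)$. The system \emph{seen from time $s$} is obtained by shifting time by $s$ and space by $X_s$. We use two facts.
\begin{enumerate}[label=F\arabic*]
\item While it is not being touched, a cup follows a free path. Just before and just after a touch, it is within distance $r$ of $X$.
\item Under $\PP$, given $\G_t$, the contents of the cups not yet inspected are i.i.d.\ Bernoulli$(\rho)$ and independent of the future clocks.
\end{enumerate}
Fact F2 holds because, given the clocks, $X$ is determined up to time $t$ by finitely many inspections, each chosen as a function of the earlier answers. Compare \cite[Lemma 3.1]{W1}.

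Constants $c,C$ may change from line to line. A sequence indexed by $N$ is \emph{negligible} if it is $O(N^{-k})$ for every $k$. Events hold \emph{with overwhelming probability} (w.o.p.) if their complements have negligible probability. A \emph{dyadic} number is one of $1,2,4,\dots$. Besides Azuma's inequality we use Bernstein's inequality: if a martingale starts at $0$, has jumps bounded by $a$, and satisfies $\langle M\rangle_t\le w$, then
\begin{equation}\label{eq:bern}
\PP\Big(\sup_{s\le t}|M_s|\ge u\Big)\le2\exp\Big(-\frac{u^2}{2w+2au}\Big).
\end{equation}

The first lemma controls the clocks on one time scale.

\begin{lemma}\label{lm:clocks}
Let $\mathcal E_K$ be the event that, for all $0\le s\le t\le2K$ and all $x$,
\[
\Pi(s,t)\le\beta(t-s)+K^{2/3},\qquad|\phi_t(x)-x|\le K^{2/3}+|x|^{1/2}.
\]
Then $\mathcal E_K$ holds w.o.p. On $\mathcal E_K$, a free path which visits $\{|x|\le CK\}$ during $[0,2K]$ has diameter at most $C'K^{2/3}$ on $[0,2K]$, where $C'$ depends only on $C$.
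\end{lemma}
\begin{proof}
Apply \eqref{eq:bern} to $\Pi(0,t)-\beta t$ and to the coordinates of the symmetric random walk $\phi_t(x)-x$. With $u=K^{2/3}+|x|^{1/2}$, the bound for the path from $x$ is $Ce^{-c\sqrt u}$. The sum of these bounds over $x$ is negligible. For the last claim, such a path must start at a point with $|x|\le C''K$.
\end{proof}

The second lemma shows that most times are good on all large scales at once. Suppose that, for integers $s\ge0$ and dyadic $K$, we have events $B_{s,K}\in\F_{s+2K}$ with $\PP(B_{s,K}\mid\F_s)\le\epsilon_K$, where $\epsilon_K$ is negligible. Given a dyadic $K_0$, call an integer $n>K_0$ \emph{regular} if none of the events $B_{(n-2K)_+,K}$ occurs, for dyadic $K\in[K_0,n)$.

\begin{lemma}\label{lm:regular}
For every $\epsilon>0$ and every sufficiently large $K_0$, w.o.p.\ all but $\epsilon N$ integers in $[1,N]$ are regular.
\end{lemma}
\begin{proof}
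By a union bound, w.o.p.\ no $B_{s,K}$ with $s\le N$ and $N^{1/4}<K<N$ occurs. Let $K\le N^{1/4}$. Along each residue class of $s$ modulo $2K$, the variables $\one_{B_{s,K}}-\PP(B_{s,K}\mid\F_s)$ are martingale differences. By Azuma's inequality, w.o.p.\ $\sum_{s\le N}\one_{B_{s,K}}\le(N+1)\epsilon_K+2KN^{2/3}$ for all such $K$. Discarding also the $K$ integers in $(K,2K]$, we find at most $K_0+(N+1)\sum_{K\ge K_0}\epsilon_K+CN^{11/12}$ irregular integers.
\end{proof}

\section{Ballistic Behavior of $X_t$}\label{sec:ball}
In this section and the next we assume A1, A2 and $0<\rho<1$. Put
\[
V_R=\sum_{0<|x|\le R}h_x,\qquad A_t=\int_0^tV_r(\xi_s)\,ds.
\]
The first lemma converts time spent near vacant sites into displacement.

\begin{lemma}\label{lm:FK}
For each $R\ge r$ there is $c_R>0$, independent of $\rho$, such that for all $t$,
\[
\E\exp\Big(-\alpha\cdot X_t+c_R\int_0^tV_R(\xi_s)\,ds\Big)\le1.
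\]
\end{lemma}
\begin{proof}
By A1 we can enlarge $\Lambda$ to a finite connected set containing $\{0<|x|\le R\}$. The form $Q$ stays positive definite: if it vanishes at $a$, then $a$ is zero on the old set and constant along the new edges. Choose $c_R>0$ with $Q(a)\ge c_R\sum_{x\in\Lambda}a_x^2$.

Let $f$ be local. Norms and inner products are those of $L^2(\mu_\rho)$. Put $a_x=\|h_xf\|$ and $f^{x,y}(\xi)=f(\xi^{x,y})$. The function $(f^{x,y}-f)^2$ is invariant under the exchange, and it vanishes unless exactly one of $x,y$ is vacant. Since $\|h_xf^{x,y}\|=a_y$,
\[
\tfrac12\|f^{x,y}-f\|^2=\|h_x(f^{x,y}-f)\|^2\ge(a_x-a_y)^2.
\]
Thus $-\langle f,\mathcal L^{ex}f\rangle$ is at least the first sum in $Q(a)$. Next, $\theta_z$ preserves $\mu_\rho$ and $h_z=h_{-z}\circ\theta_z$, so $\langle f,h_z\,(f\circ\theta_z)\rangle\le a_za_{-z}$. Therefore the operator
\[
\mathcal Tf=\mathcal L^{ex}f+\sum_zq(z)h_z\big(e^{-\alpha\cdot z}f\circ\theta_z-f\big)+c_RV_Rf
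\]
satisfies $\langle f,\mathcal Tf\rangle\le-Q(a)+c_R\sum_{x\in\Lambda}a_x^2\le0$. It is a bounded perturbation of $\mathcal L^{ex}$, for which local functions are a core. Hence $e^{t\mathcal T}$ is a contraction on $L^2(\mu_\rho)$. By the Feynman--Kac formula, the expectation in the lemma equals $\langle1,e^{t\mathcal T}1\rangle$.
\end{proof}

The second lemma is needed only in one dimension. It says that, measured with the clock $A$, the tagged particle spends little time in any short interval, whatever the initial configuration.

\begin{lemma}\label{lm:porous}
Let $d=1$. There is $\delta>0$ such that, w.o.p.\ under $\PP^\xi$ and uniformly in $\xi$,
\[
\int_0^{2K}\one\{|X_s-y|\le K^{2/3}\}\,dA_s\le CK^{1-\delta}\qquad\text{for all }y.
\]
\end{lemma}
\begin{proof}
Let $\omega(s,t)$ be the diameter of the range of $X$ on $[s,t]$. We first show that, w.o.p.\ and uniformly in $\xi$, for all $0\le s\le t\le2K$,
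\begin{equation}\label{eq:two}
C_1^{-1}(A_t-A_s)-C_1K^{2/3}\le\omega(s,t)\le C_1(A_t-A_s)+C_1K^{2/3}.
\end{equation}
Since $A$ is Lipschitz and $\omega$ increases with the interval, we may take $s,t$ to be integers. By the Markov property and a union bound, it suffices to treat $s=0$ and one fixed $t$.

The number $J_t$ of jumps of $X$ has intensity at most $\beta V_r$. So $\exp(J_t-(e-1)\beta A_t)$ is a supermartingale. As $\omega(0,t)\le rJ_t$, this gives the upper bound.

For the lower bound, let $m\ge K^{2/3}$ be an integer and put
\[
E_m=\mathcal E_K\cap\Big\{\sup_{s\le t}|X_s|\le m,\ A_t\ge C_2m\Big\}.
\]
On $\mathcal E_K$, no free path from $\{|x|>C_3m\}$ enters $[-m-r,m+r]$ by time $2K$, where $C_3$ depends only on $r$. By F1, the corresponding cups affect neither $X$ nor $A$ as long as $|X|\le m$. So $E_m$ depends only on the clocks and on $(\xi_0(x))_{|x|\le C_3m}$. Lemma \ref{lm:FK} with density $1/2$ gives
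\[
\PP^\xi(E_m)\le2^{2C_3m}\int\PP^{\xi'}(E_m)\,\mu_{1/2}(d\xi')\le2^{2C_3m}e^{|\alpha|m-c_rC_2m}\le e^{-m}
\]
if $C_2$ is large. Hence w.o.p.\ $\mathcal E_K$ holds and no $E_m$ does. Taking $m=\max(\lceil K^{2/3}\rceil,\omega(0,t))$ completes the proof of \eqref{eq:two}.

Assume \eqref{eq:two}, and let $I=[y-K^{2/3},y+K^{2/3}]$. Call $A_t-A_s$ the mass of $[s,t]$. Fix an integer $M\ge\max(2,4C_1^2)$. Cut a time interval of mass $a$ into $M$ consecutive pieces of equal mass. If $X$ visits $I$ during every piece, then
\[
a/C_1-C_1K^{2/3}\le2K^{2/3}+2\big(C_1a/M+C_1K^{2/3}\big),
\]
and so $a\le C_4K^{2/3}$. Thus an interval of larger mass has a piece during which $X$ avoids $I$.

Start from $[0,2K]$, which has mass at most $CK$. Cut it, discard one such piece, and repeat in the remaining pieces. Stop at the first generation $j$ whose pieces have mass at most $C_4K^{2/3}$. Then $M^j\le CK^{1/3}$, and the integral in the lemma is at most $(M-1)^jC_4K^{2/3}$. This proves the claim, with $\delta$ defined by $M-1=M^{1-3\delta}$.
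\end{proof}

Let $\chi_s(x)=1$ if an empty cup is at $x\in\Z^d$ at time $s$, and $\chi_s(x)=0$ otherwise. Let $g_t$ be the transition kernel of the random walk with rates $p$, and define
\[
u_{n,y}(s)=\sum_xg_{n-s}(x-y)\chi_s(x),\qquad0\le s\le n.
\]
The third lemma says that one dyadic time scale changes this average very little.

\begin{lemma}\label{lm:density}
There is $\delta'>0$ such that, w.o.p.\ under $\PP^\xi$ and uniformly in $\xi$,
\begin{equation}\label{eq:density}
|u_{n,y}(n-K)-u_{n,y}(0)|\le K^{-\delta'}\quad\text{for all integers }n\in[K,2K]\text{ and all sites }|y|\le K^2.
\end{equation}
\end{lemma}
\begin{proof}
By A1, $\sum_zp(z)(1-\cos(k\cdot z))\ge c|k|^2$ on $[-\pi,\pi]^d$. Fourier inversion and Parseval's identity then give, for $t\ge1$ and $|z|\le r$,
\begin{equation}\label{eq:kernel}
g_t\le Ct^{-d/2},\quad|g_t(x+z)-g_t(x)|\le Ct^{-(d+1)/2},\quad\sum_x|g_t(x+z)-g_t(x)|^2\le Ct^{-1-d/2}.
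\end{equation}
It suffices to treat fixed $n,y$. An empty cup jumps with rates $p$, except that its jump from $X+z$ to $X$ has rate $q(z)$ instead of $p(z)$. Since $g$ solves the heat equation for $p$, Dynkin's formula gives
\begin{align*}
u_{n,y}(n-K)-u_{n,y}(0)=M_{n-K}+\int_0^{n-K}\sum_z&\big(q(z)-p(z)\big)h_z(\xi_s)\\
&\times\big[g_{n-s}(X_s-y)-g_{n-s}(X_s+z-y)\big]\,ds,
\end{align*}
where $M$ is a martingale. Here $K\le n-s\le2K$. By \eqref{eq:kernel}, $M$ has jumps at most $C/K$ and $\langle M\rangle_{n-K}\le CK^{-1/2}$. So $|M_{n-K}|\le K^{-1/8}$ w.o.p., by \eqref{eq:bern}.

If $d\ge2$, the integral is $O(K^{-1/2})$ by \eqref{eq:kernel}. Let $d=1$. The times with $|X_s-y|>K^{2/3}$ make a negligible contribution, by \eqref{eq:bern} applied to the walk with kernel $g$. The other times contribute at most
\[
\frac CK\int_0^{2K}\one\{|X_s-y|\le K^{2/3}\}\,dA_s\le CK^{-\delta}
\]
w.o.p., by Lemma \ref{lm:porous}.
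\end{proof}

We can now prove that the motion is ballistic.

\begin{lemma}\label{lm:ball}
There is $\kappa>0$ such that $\alpha\cdot X_N\ge2\kappa N$ w.o.p.
\end{lemma}
\begin{proof}
Let $B_{s,K}$ be the event that $\mathcal E_K$ or \eqref{eq:density} fails for the system seen from time $s$. Lemma \ref{lm:regular} applies, by the Markov property. Take $\epsilon=1/4$, and take $K_0$ so large that also $\sum_{K\ge K_0}K^{-\delta'}\le(1-\rho)/4$, the sum being over dyadic $K$.

By Hoeffding's inequality and \eqref{eq:kernel}, w.o.p.\ $u_{n,y}(0)\ge\frac34(1-\rho)$ for all integers $n\in[\sqrt N,N]$ and all $|y|\le N^2$. Also w.o.p.\ $|X_n|\le N^2$ for all $n\le N$. Assume both events, and let $n\in[\sqrt N,N]$ be regular.

The intervals $[(n-2K)_+,n-K]$, for dyadic $K\in[K_0,n)$, tile $[0,n-K_0]$. For each of them $|X_n-X_{(n-2K)_+}|\le CK\le K^2$, as $K_0$ is large. Summing \eqref{eq:density} over these intervals gives
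\[
\sum_xg_{K_0}(x-X_n)\chi_{n-K_0}(x)=u_{n,X_n}(n-K_0)\ge\tfrac12(1-\rho).
\]
So at time $n-K_0$ there is an empty cup within a constant distance $R_1$ of $X_n$. Now use F1 and the event $\mathcal E_{K_0}$ seen from time $n-2K_0$. This cup stays within a constant distance $R\ge r$ of the tagged particle up to time $n$. Hence $\int_{n-1}^nV_R(\xi_s)\,ds\ge1$.

It follows that $\int_0^NV_R(\xi_s)\,ds\ge N/2$ w.o.p. By Lemma \ref{lm:FK}, the probability that this holds and $\alpha\cdot X_N\le c_RN/4$ is at most $e^{-c_RN/4}$.
\end{proof}

\section{Regenerative Structure and Limit Theorems}\label{sec:regen}
We look for times after which the tagged particle meets only new cups. Given $L,\gamma>0$, put
\[
\mathcal C=\{x:\alpha\cdot x\le L-\gamma|x|\}.
\]
Call an integer $n$ \emph{ready} if, at time $n$, every cup touched so far lies in $X_n+\mathcal C$. The first lemma says that ready times are frequent.

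\begin{lemma}\label{lm:ready}
There are $L,\gamma,c>0$ such that w.o.p.\ at least $cN$ integers in $[1,N]$ are ready.
\end{lemma}
\begin{proof}
Call $n$ a record if $\alpha\cdot(X_n-X_j)\ge\kappa(n-j)$ for all integers $0\le j\le n$. The running maximum of $\alpha\cdot X_n-\kappa n$ increases only at records, and then by at most $C\,\Pi(n-1,n)$. By Lemma \ref{lm:ball}, w.o.p.\ it reaches $\kappa N$ by time $N$. Also $\sum_{n\le N}\Pi(n-1,n)^2\le CN$ w.o.p., since the terms are i.i.d.\ with all moments finite. By the Cauchy--Schwarz inequality, w.o.p.\ there are at least $2cN$ records in $[1,N]$.

Apply Lemma \ref{lm:regular} with $\epsilon=c$, where $B_{s,K}$ is the failure of $\mathcal E_K$ seen from time $s$. It remains to show that a regular record $n$ is ready. Consider a cup at $X_n+x$ at time $n$, last touched at time $s\le n$. Let $K\ge K_0$ be the smallest dyadic number with $2K\ge n-s$. Then $K<n$, and the time window $[(n-2K)_+,n]$ contains $[s,n]$. By F1 and Lemma \ref{lm:clocks},
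\[
|x|\le CK,\qquad|X_n+x-X_{\lceil s\rceil}|\le CK^{2/3}.
\]
As $n$ is a record, $\alpha\cdot x\le-\kappa(n-s-1)+CK^{2/3}$. Either $K=K_0$ or $n-s>K$. In both cases $x\in\mathcal C$, if $\gamma$ is small and $L$ is large.
\end{proof}

Let $W$ consist of all the clocks and the path of $X$, and let $W^{(n)}$ be $W$ seen from time $n$. For $b>0$ put $H=\{x:\alpha\cdot x\le-b\}$. Let $\zeta=\zeta(W)$ be the first time at which a cup that started in $H$ is touched, and let $D=\{\zeta=\infty\}$. Call an integer $n$ \emph{fresh} if, at time $n$, every cup touched so far lies in $X_n+H$. Being ready and being fresh at time $n$ are events in $\G_n$.

\begin{lemma}\label{lm:D}
For $b$ large, $\PP(D)\ge1/2$ and $\PP(N<\zeta<\infty)$ is negligible. On the event that $n$ is fresh, the conditional law of $\zeta(W^{(n)})$ given $\G_n$ is the law of $\zeta$, and for every measurable $B$,
\begin{equation}\label{eq:restart}
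\PP\big(W^{(n)}\in B\cap D\mid\G_n\big)=\PP(W\in B\cap D).
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $\zeta\in(n,n+1]$ and that $\mathcal E_n$ holds. By F1 and Lemma \ref{lm:clocks}, the cup touched at time $\zeta$ started within distance $Cn^{2/3}$ of $X_n$. Hence $\alpha\cdot X_n\le Cn^{2/3}$. By Lemma \ref{lm:ball}, $\PP(n<\zeta\le n+1)$ is negligible, uniformly in $b$. Only finitely many cups are touched by a fixed time $t$, so $\PP(\zeta\le t)\to0$ as $b\to\infty$. This proves the first two claims.

At a fresh time $n$, replace the contents of the cups in $X_n+H$ by new Bernoulli variables. By F2, the modified system seen from time $n$ has conditional law $\PP$ given $\G_n$. Its cups and tagged particle move as in the true system until one of the modified cups is touched. So the two systems have the same $\zeta$, and the same $W$ if $\zeta=\infty$.
\end{proof}

Fix such a $b$ and write $\PP_D=\PP(\,\cdot\mid D)$. The third lemma leads from a ready time to a fresh one.

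\begin{lemma}\label{lm:move}
Let $y$ be a finite sum of elements of $\supp q$ with $\alpha\cdot y\ge L+b$. There is $c_y>0$ such that, on the event that $n$ is ready,
\[
\PP(n+1\text{ is fresh},\ X_{n+1}=X_n+y\mid\G_n)\ge c_y.
\]
\end{lemma}
\begin{proof}
Shift space so that $X_n=0$, and write $y=z_1+\dots+z_k$ with $q(z_i)>0$. Since $y\notin\mathcal C$, the cup at $y$ is untouched. It is empty with conditional probability $1-\rho$.

By A1, any permutation of finitely many cups is a product of exchanges along edges that avoid the tagged particle. So, if the cup at $y$ is empty, some fixed finite sequence of rings does the following. For $i=1,\dots,k$, it carries this cup to $X+z_i$ and rings the jump clock $z_i$. It then carries this cup to $0$ and puts every other cup back where it was at time $n$. No other cup is touched.

Let $\Delta$ be a large box containing all sites used. With positive probability, during $(n,n+1]$ the jump clocks and the edges meeting $\Delta$ ring exactly in this sequence. Cups outside $\Delta$ are then moved only by the remaining clocks, which are independent. A cup at $x\in\mathcal C\setminus\Delta$ needs at least $\gamma|x|/(r|\alpha|)$ jumps to leave the half-space $\{w:\alpha\cdot w\le L\}$. By Poisson tails, if $\Delta$ is large, no such cup does so with probability at least $1/2$. In that case all touched cups end in this half-space, which is contained in $y+H$.
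\end{proof}

By Lemma \ref{lm:ball} there is $z_0\in\supp q$ with $\alpha\cdot z_0>0$, so such $y$ exist.

Fix $N$. Let $S_1$ be the first ready time in $[\sqrt N,\infty)$. Given $S_j<\infty$, put
\[
U_j=\begin{cases}S_j+1+\zeta(W^{(S_j+1)})&\text{if }S_j+1\text{ is fresh},\\S_j+1&\text{otherwise}.\end{cases}
\]
If $U_j<\infty$, let $S_{j+1}$ be the first ready time in $[U_j,\infty)$. If $U_j=\infty$, stop and set $\tau=S_j+1$. The $S_j$ are stopping times for $(\G_t)$, and
\begin{equation}\label{eq:factor}
\{\tau=n\}=E_n\cap\{W^{(n)}\in D\},\qquad E_n=\{n\text{ is fresh and }S_j=n-1\text{ for some }j\}\in\G_n.
\end{equation}

\begin{lemma}\label{lm:tau}
For each $N$, $\tau$ is a.s.\ finite and $W^{(\tau)}$ has law $\PP_D$. Moreover, $\tau\le N$ w.o.p.
\end{lemma}
\begin{proof}
By Lemma \ref{lm:ready} there are a.s.\ infinitely many ready times. By Lemmas \ref{lm:D} and \ref{lm:move}, $\PP(U_j=\infty\mid\G_{S_j})\ge c$ whenever trial $j$ takes place. So $\tau<\infty$ a.s. The law of $W^{(\tau)}$ follows from \eqref{eq:restart} and \eqref{eq:factor}.

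W.o.p.\ there are at most $N^{1/3}$ trials. By Lemma \ref{lm:D}, w.o.p.\ each failed trial has $U_j-S_j\le1+N^{1/3}$. If also $\tau>N$, then every ready time in $[\sqrt N,N-1]$ lies in the interval $[S_j,U_j)$ of a failed trial. There are then only $O(N^{2/3})$ ready times in $[1,N]$. By Lemma \ref{lm:ready}, this has negligible probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The proof has four steps.

\emph{S1. Comparison with a renewal process.} Let
\[
F=\{\zeta>\sqrt N,\ \tau\le N,\ \Pi(0,\tau)\le2\beta N\}.
\]
By Lemmas \ref{lm:D} and \ref{lm:tau}, $\PP(F\triangle D)$ is negligible. So is the total variation distance $\delta_N$ between $\PP_D$ and $\PP(\,\cdot\mid F)$.

Since $\tau>\sqrt N$, the event $F\cap\{\tau=n\}$ also has the form \eqref{eq:factor}, with $E_n$ replaced by a smaller event of $\G_n$. By \eqref{eq:restart}, under $\PP(\,\cdot\mid F)$ the block $(\tau,(X_t)_{t\le\tau})$ is independent of $W^{(\tau)}$, and $W^{(\tau)}$ has law $\PP_D$. Let $\lambda_N$ be the law of this block.

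Thus, up to an error $\delta_N$, a path with law $\PP_D$ is a $\lambda_N$-block followed by an independent path with law $\PP_D$. Let $X^N$ be the concatenation of i.i.d.\ $\lambda_N$-blocks. Each block lasts at least one unit of time, so iteration gives
\begin{equation}\label{eq:TV}
\big\|\PP_D\big((X_s)_{s\le t}\in\cdot\big)-\operatorname{Law}\big((X^N_s)_{s\le t}\big)\big\|_{TV}\le\lceil t\rceil\delta_N.
\end{equation}

\emph{S2. The constants $v$ and $\Sigma$.} Let $(\tau_i,Y_i)$ be the durations and displacements of the blocks. Put
\[
v_N=\frac{\E Y_1}{\E\tau_1},\qquad Z_i=Y_i-v_N\tau_i,\qquad\Sigma_N=\frac{\E[Z_1Z_1^{\mathsf T}]}{\E\tau_1}.
\]
We have $1\le\tau_i\le N$, and each block has diameter at most $CN$. So $|Z_i|\le CN^2$. With $\nu(t)=\min\{k:\tau_1+\dots+\tau_k>t\}$,
\begin{equation}\label{eq:sum}
X^N_t-v_Nt=\sum_{i\le\nu(t)}Z_i+O(N^2).
\end{equation}
Since $t<\E\nu(t)\,\E\tau_1\le t+N$, Wald's identities give, for unit vectors $u$,
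\begin{equation}\label{eq:wald}
\E X^N_t=v_Nt+O(N^2),\qquad\sqrt{\operatorname{Var}(u\cdot X_t^N)}=\sqrt{t\,u\cdot\Sigma_Nu}+O(N^3).
\end{equation}
Take $t=N^k$ with $k$ fixed. The fourth moments of $X_t$ and $X^N_t$ are polynomially bounded in $N$. By \eqref{eq:TV}, the estimates \eqref{eq:wald} therefore also hold for $X_t$ under $\PP_D$. They hold as well with $2N$ in place of $N$, for the same $t$. As $k$ is arbitrary, $v_{2N}-v_N$ and $\Sigma_{2N}-\Sigma_N$ are negligible. Hence there are $v$ and $\Sigma$ such that
\begin{equation}\label{eq:fast}
v_N-v\ \text{ and }\ \Sigma_N-\Sigma\ \text{ are negligible along dyadic }N.
\end{equation}

\emph{S3. Limit theorems.} Fix $T\ge1$. Given $n$, take a dyadic $N$ with $N\le n^{1/100}<2N$. By \eqref{eq:TV} and \eqref{eq:fast}, on $[0,nT]$ we may replace $X$ under $\PP_D$ by $X^N$, and $v$ by $v_N$, with negligible errors. By Azuma's inequality, w.o.p.\ in $n$,
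\[
\Big|\sum_{i\le k}Z_i\Big|+\Big|\sum_{i\le k}(\tau_i-\E\tau_1)\Big|\le n^{2/3}\qquad\text{for all }k\le nT+1.
\]
With \eqref{eq:sum}, this gives $|X_n-vn|\le2n^{2/3}$ w.o.p. The strong law under $\PP_D$ follows from the Borel--Cantelli lemma and from $\Pi(n,n+1)=o(n)$.

The same bound shows that $\sup_{t\le T}|\nu(nt)\E\tau_1/n-t|\to0$ in probability. The process $n^{-1/2}\sum_{i\le nt/\E\tau_1}Z_i$ has independent centered increments bounded by $CN^2/\sqrt n\to0$, and its covariance tends to $t\Sigma$. By Donsker's theorem for triangular arrays, it converges to $\Sigma^{1/2}B$. With \eqref{eq:sum}, this proves \eqref{eq:limits} under $\PP_D$.

Under $\PP$, fix any $N$. By Lemma \ref{lm:tau}, the path $X_{\tau+\cdot}-X_\tau$ has the law of $X$ under $\PP_D$, and $\tau$ is a.s.\ finite. So \eqref{eq:limits} holds under $\PP$ too. Lemma \ref{lm:ball} gives $\alpha\cdot v\ge2\kappa$.

\emph{S4. Nondegeneracy.} Suppose $u\cdot z\ne0$ for some $z\in\supp q$. For a large fixed $k$, Lemma \ref{lm:move} applies to $y=kz_0$ and to $y=kz_0+z$. For each of these two values, the event $\{\tau=S_1+1,\ X_\tau=X_{S_1}+y\}$ has conditional probability at least $c$ given $\G_{S_1}$. The two resulting values of $u\cdot(X_\tau-v_N\tau)$ differ by $u\cdot z$. Moreover, $\{\zeta>\sqrt N\}$ belongs to $\G_{S_1}$, has probability at least $1/2$, and differs from $F$ by an event of negligible probability. Hence $|u\cdot Z_1|\ge|u\cdot z|/2$ with probability bounded below, for all large $N$. So $u\cdot\Sigma_Nu\ge c/N$. By \eqref{eq:fast}, this is impossible if $u\cdot\Sigma u=0$.
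\end{proof}

\section{The Model with Removals}\label{sec:rem}
We keep the construction of Section \ref{sec:graph}, with two changes. A cup is emptied whenever it is to the left of the tagged particle, and a cup is also called touched when it changes side. Fact F1 and Lemmas \ref{lm:clocks} and \ref{lm:regular} remain true. Following \cite{W1}, call a cup \emph{white} if it has always been on the right and has never been inspected. Fact F2 holds for the white cups, and the contents of the other cups are $\G_t$-measurable.

Here ballistic behavior follows from counting removals.

\begin{lemma}\label{lm:ballrem}
Assume A3 and $\bar q>0$. There is $\kappa>0$ such that $X_N\ge2\kappa N$ w.o.p.
\end{lemma}
\begin{proof}
Let $I_j$ be the indicator that some site $X+z$, $z\in\supp q$, is occupied at some time in $[j,j+1]$. Apply \eqref{eq:bern} to the martingale $X_t-\int_0^t\sum_zzq(z)h_z(\xi_s)\,ds$. W.o.p., for all integers $0\le s\le t\le N$,
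\[
X_t-X_s\ge\bar q(t-s)-C\sum_{s\le j<t}I_j-N^{2/3}.
\]
By A3, a blocking particle is removed within unit time with probability at least $c$. So, if $I_j'$ is the indicator of a removal in $(j,j+2]$, then $\E[I'_j-cI_j\mid\F_j]\ge0$. Apply Azuma's inequality to even and odd $j$ separately. W.o.p., for all such $s,t$,
\[
c\sum_{s\le j<t}I_j\le2\,\#\{\text{removals in }(s,t+1]\}+N^{2/3}.
\]
A particle removed in $(s,t+1]$ is to the right of $X_s$ at time $s$, and it then follows a free path until it is touched. On $\mathcal E_N$, its position at time $s$ is therefore at most $\max_{s\le j\le t}X_j+CN^{2/3}$. This bounds the number of removals, and we obtain
\[
X_t-X_s\ge\bar q(t-s)-C\Big(\max_{s\le j\le t}X_j-X_s\Big)-CN^{2/3}.
\]
Take $t=N$. The choice $s=0$ gives $\max_{j\le N}X_j\ge cN$. Choosing for $s$ a time at which this maximum is attained gives $X_N\ge cN-CN^{2/3}$.
\end{proof}

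\begin{proof}[Proof of Theorem \ref{thm:rem}]
Let $\tau$ now be the first integer $n\ge1$ at which no touched cup is on the right of the tagged particle. All cups on the right are then white. By F2, the system seen from time $\tau$ is a copy of the original one, independent of $\G_\tau$.

The proof of Lemma \ref{lm:ready} applies with $\alpha=1$, using Lemma \ref{lm:ballrem}. At a ready time $n$, no touched cup is to the right of $X_n+L$. Fix $z_0>0$ in $\supp q$. Following the path in A3 backwards, we can carry an empty cup from the left to $X+z_0$, and then jump by $z_0$. This moves no cup on the right of the new position. Repeat this $k$ times during $(n,n+1]$, where $kz_0>L$. Require also that no other jump clock rings, and that no other edge meeting $[X_n-r,X_n+kz_0]$ rings. This event has conditional probability at least $c_k>0$, and it forces $\tau\le n+1$.

By Lemma \ref{lm:ready}, $\PP(\tau>N)$ is negligible. So $\tau$ and $\Pi(0,\tau)$ have all moments. The limit theorems for renewal-reward processes give \eqref{eq:limits}, with
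\[
v=\frac{\E X_\tau}{\E\tau},\qquad\sigma^2=\frac{\E(X_\tau-v\tau)^2}{\E\tau}.
\]
Lemma \ref{lm:ballrem} gives $v>0$. The construction above, at time $0$, gives $\PP(\tau=1,X_\tau=kz_0)>0$ for all large $k$. Hence $\sigma^2>0$.

We turn to \eqref{eq:explicit}. Let $\bar\xi_t(x)=\E[\xi_t(x)\mid\G_t]$, which equals $\rho$ for a white cup and $0$ or $1$ otherwise. Put $a=\bar\xi_t(1)$ and
\[
Y_t=\ell X_t-\frac1{p_2}\sum_{x\ge1}\big(\bar\xi_t(x)-\rho\big).
\]
The sum is finite, and it vanishes at times $0$ and $\tau$. In the filtration $(\G_t)$, the jumps of $Y$ are as follows.
\[
\begin{array}{l|c|c}
\text{event}&\text{rate}&\text{jump of }Y\\\hline
\text{ring of the edge }\{X-1,X+1\}&p_2&a/p_2\\
\text{jump to the right}&q_1(1-a)&1/q_1+a/p_2\\
\text{failed jump to the right}&q_1a&-(1-a)/p_2\\
\text{jump to the left}&q_{-1}&-1/q_1
\end{array}
\]
Hence $M_t=Y_t-(1-q_{-1}/q_1)t$ is a martingale, and $\langle M\rangle$ grows at rate
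\[
\Gamma=\frac a{p_2}+\frac{1-a}{q_1}+\frac{q_{-1}}{q_1^2}+\frac{(p_2+q_1)\,a(1-a)}{p_2^2}.
\]
For a process $f$, write $[f]=\E\int_0^\tau f\,dt/\E\tau$. Optional stopping at $\tau$ gives the formula for $v$. It also gives $\ell^2\sigma^2=[\Gamma]$, because $M_\tau=\ell(X_\tau-v\tau)$.

It remains to compute $[\Gamma]$. From $v=q_1[1-a]-q_{-1}$ we get $[1-a]=(v+q_{-1})/q_1$ and $[a]=\rho v/p_2$. Next, consider $X_t$ plus the number of nonwhite cups on the right. This quantity increases by one at rate $p_2+q_1$ when the cup at $X+1$ is white, and it does not change otherwise. At time $\tau$ it equals $X_\tau$. So $(p_2+q_1)[a(1-a)]=\rho(1-\rho)v$. Substituting these values in $[\Gamma]$ gives \eqref{eq:explicit}.
\end{proof}

\section{A Nonzero Drift with Zero Velocity}\label{sec:zero}
We return to the model without removals, with the rates of Theorem \ref{thm:zero}. The tagged particle stays on the axis $\Z e_1$, and we identify $X_t$ with its first coordinate. The first lemma says that cups leave the axis, whatever the tagged particle does.

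\begin{lemma}\label{lm:axis}
Condition on all the jump clocks and on the past at a stopping time $s$. For any given cup, the following hold with constants depending only on $d$.
\begin{enumerate}[label=(\roman*)]
\item It visits the axis after time $s+u$ with probability at most $Cu^{-3/2}$.
\item Its expected time on the axis after time $s$ is at most $C$.
\item If it is off the axis at time $s$, it stays off forever with probability at least $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y\in\Z^{d-1}$ be the transverse position of the cup. Jumps of the tagged particle do not change $Y$. So $Y$ is a simple random walk in which some jumps to $0$ are suppressed. Each $|Y_i|$ has the upward rates of a reflected simple random walk, and downward rates no larger than those of that walk. Couple each coordinate monotonically with such a walk. This gives a simple random walk $Y'$ on $\Z^{d-1}$, with the same starting point, such that $|Y_i'|\le|Y_i|$ for all $i$. The claims are standard for visits of $Y'$ to $0$, since $d-1\ge5$.
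\end{proof}

The second lemma gives a velocity at every density.

\begin{lemma}\label{lm:cont}
For each $k$ there is a continuous function $v:[0,1]\to\R$ such that $X_t/t\to v(\rho)$ in $L^2$.
\end{lemma}
\begin{proof}
Fix $T\ge1$ and $t\ge0$. Let $S$ be the first of the times $t+T,t+2T,\dots$ with $\Pi(S-T,S)=0$. Given $S$, the expected number of jump-clock rings in $(S-(i+1)T,S-iT]$ is at most $\beta T+1$ for each $i\ge1$. By Lemma \ref{lm:axis}(i), the probability that some cup inspected before $S$ is inspected again after $S$ is at most
\[
C(\beta T+1)\sum_{i\ge1}(iT)^{-3/2}\le CT^{-1/2}.
\]
At time $S$, resample the contents of all inspected cups. By F2, this produces a copy $X'$ of $X$ which is independent of $\G_S$. It equals $X_{S+\cdot}-X_S$ outside an event of probability $CT^{-1/2}$.

Since $S-t$ has geometric tails, $\Pi(t,S)$ and $\Pi(t+n,S+n)$ are bounded in $L^2$, uniformly in $t,n$. Also, increments of $X$ over a time $n\ge1$ have $L^4$ norm at most $Cn$. By H\"older's inequality,
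\[
\|X_{t+n}-X_t-X'_n\|_2\le C_T+CT^{-1/8}n,
\]
uniformly in $t$ and $\rho$. Given $\epsilon>0$, choose $T$ and then $n$ so that the right side is at most $\epsilon n$. Then
\[
\big\|\E[X_{t+n}-X_t\mid\G_t]-\E X_n\big\|_2\le\epsilon n.
\]
Sum over $t=0,n,2n,\dots$. The increments minus their conditional means are orthogonal and bounded in $L^2$. Hence $\limsup_{t\to\infty}\|X_t/t-\E X_n/n\|_2\le\epsilon$. So $X_t/t$ converges in $L^2$ to a constant $v(\rho)$, and $|v(\rho)-\E X_n/n|\le\epsilon$ for all $\rho$.

Given the clocks, the mean of $X_n$ is a polynomial in $\rho$, bounded by $k\,\Pi(0,n)$ on $[0,1]$. Thus $\E X_n$ is continuous in $\rho$, and so is $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
We have $v(0)=(k-1)/2>0$. By Lemma \ref{lm:cont}, it suffices to show that $v(1/2)<0$. Let $\rho=1/2$. The constants below do not depend on $k$.

After a failed jump to the right, the cup at $X+e_1$ cannot change until an edge at that site or a leftward jump clock rings. These clocks have total rate $2d+1$. So the expected number of rightward attempts by time $t$ which find a new full cup is at most $1+(2d+1)t$. By F2, the expected number which find a new empty cup is the same. Leftward attempts have total rate $1$. Hence the expected number of distinct cups inspected by time $t$ is at most $C(t+1)$.

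After a jump to the right, the cup just used is behind the tagged particle. It stays behind at least until one of its $2d$ edges or a leftward jump clock rings. With probability $(2d-2)/(2d+1)$, the first such ring takes it off the axis. By Lemma \ref{lm:axis}(iii), it then never returns with probability at least $c$. So each inspected cup is used for at most $C$ rightward jumps on average. The expected number of rightward jumps by time $t$ is therefore at most $C(t+1)$.

Let $n_s$ be the number of inspected cups on the axis at time $s$. By Lemma \ref{lm:axis}(ii), $\E\int_0^tn_s\,ds\le C(t+1)$. By F2, the conditional rate of leftward displacement given $\G_s$ is at least
\[
\frac1{2k}\Big(\sum_{j=1}^kj-kn_s\Big)=\frac{k+1}4-\frac{n_s}2.
\]
Hence $v(1/2)\le C-(k+1)/4$, which is negative for large $k$.
\end{proof}

\end{document}
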